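\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[No sharp rings for the pinwheel tiling]
{Absence of sharp rings in the diffraction of the pinwheel tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diffraction measure of the Conway--Radin pinwheel tiling, and more generally every spectral measure of its translation action, gives no mass to any circle of positive radius. Thus the sharp rings expected on numerical grounds do not exist. For suitable weights they are missed only by a logarithmic factor, which comes from the fluctuations of the orientations of the tiles.
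\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $T\subset\C=\R^2$ be the right triangle with vertices $-1$, $1$ and $1+i$, and let $\la=2+i$. The triangle $P=\bar\la T$ is the union of the five copies $P_1,\dots,P_5$ of $T$ shown in Figure~\ref{fig}. Iterating this dissection of Conway produces the pinwheel tilings \cite{R1}. Let $X$ be the space of tilings of the plane whose finite patches are congruent to patches in the $n$-fold dissections of the triangles $5^{n/2}T$. Translations act on $X$ with a unique invariant probability measure \cite{R2,MPS}. We ask whether the spectrum of this action can charge a circle, and we prove:

\begin{theorem}\label{main}
For every $f\in L^2(X)$ and every $r>0$, the spectral measure $\sigma_f$ gives no mass to the circle $\{|\xi|=r\}$. In particular, the diffraction of the pinwheel tiling has no sharp rings.
\end{theorem}

\begin{figure}[ht]
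\begin{tikzpicture}[scale=1.5]
\draw[thick] (-2,1)--(2,-1)--(3,1)--cycle;
\draw (0,1)--(0,0)--(2,1)--(2,-1);
\draw (0,0)--(2,0);
\node at (-0.55,0.66) {$P_1$};
\node at (0.55,0.66) {$P_2$};
\node at (1.45,0.3) {$P_3$};
\node at (1.45,-0.33) {$P_4$};
\node at (2.35,0.5) {$P_5$};
\node[above] at (-2,1) {$-2+i$};
\node[above] at (0,1) {$i$};
\node[above] at (2,1) {$2+i$};
\node[above] at (3,1) {$3+i$};
\node[below left] at (0,0) {$0$};
\node[right] at (2,0) {$2$};
\node[below] at (2,-1) {$2-i$};
\end{tikzpicture}
\caption{The vertices are $\{i,-2+i,0\}$ for $P_1$, $\{i,2+i,0\}$ for $P_2$, $\{2,0,2+i\}$ for $P_3$, $\{2,0,2-i\}$ for $P_4$ and $\{2+i,2-i,3+i\}$ for $P_5$.}\label{fig}
\end{figure}

We write $e_\xi(z)=\exp(2\pi i\operatorname{Re}(\bar\xi z))$, and $\sigma_f$ is the measure for which $\int e_\xi(z)\,d\sigma_f(\xi)$ is the correlation of $f(\cdot-z)$ with $f$. The \emph{control point} $c(t)$ of a tile $t$ is the point of $t$ at distance $1/2$ from both legs. Its \emph{orientation} is $o(t)=u^4$, where $u$ is any unit vector parallel to a leg. For a continuous function $w$ on the unit circle, the diffraction measure $\widehat\gamma_w$ is the Fourier transform of the autocorrelation of $\sum_t w(o(t))\delta_{c(t)}$. The usual diffraction corresponds to $w=1$, and a \emph{sharp ring} is a circle of positive radius and positive mass. By Dworkin's argument \cite{D,BL}, if $\phi\in C_c^\infty(\R^2)$ is real and radial, then
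\begin{equation}\label{dworkin}
f_w(\om)=\sum_{t\in\om}w(o(t))\phi(c(t))\quad\text{satisfies}\quad
\sigma_{f_w}=|\widehat\phi|^2\,\widehat\gamma_w .
\end{equation}
So the second assertion of Theorem~\ref{main} follows from the first, for every $w$.

Radin \cite{R2} proved that the spectrum of $X$ is rotation invariant. Moody, Postnikoff and Strungaru \cite{MPS} showed that the diffraction is circularly symmetric, so that its only Bragg peak is at the origin. Baake, Frettl\"oh and Grimm \cite{BFG1,BFG2} observed that the control points lie in a countable union of rotated square lattices. They found numerically a ring pattern close to the powder diffraction of $\Z^2$; see also \cite{GD}. Sharp rings have been expected since then, and determining their positions and intensities is one of the open problems collected in \cite{A}. Theorem~\ref{main} solves this problem. A second question in \cite{A}, whether there is an absolutely continuous component, is not answered here.

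The cocycle methods developed for substitution spectra \cite{BGM,BS,ST} treat tilings with finitely many tiles up to translation, and they compare exponential growth rates. Such a comparison cannot exclude the rings, as the next result shows. Put $A(r,\eta)=\{\xi:\,||\xi|-r|\le\eta\}$.

\begin{theorem}\label{almost}
Let $r=|\xi|$ with $\xi\in\Z[i]\setminus\{0\}$. There are a continuous weight $w$ and $c>0$ such that, for all small $\eta$,
\[
\widehat\gamma_w(A(r,\eta))\ge c\,|\log\eta|^{-1/2}(\log|\log\eta|)^{-4}.
\]
\end{theorem}

The radial part of $\widehat\gamma_w$ therefore has local dimension zero at $r$, just as it would have at an atom. We do not claim this lower bound for $w=1$.

Our use of fluctuations has a parallel in the work of Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL}. They consider a measure whose dimension lies exactly at the threshold for absolute continuity of its projection, and they decide the matter using the Gaussian fluctuations of Birkhoff sums in a Markov coding. Here the threshold is the one for atoms, and the Birkhoff sum is the orientation of a tile relative to its ancestor $n$ levels higher. It spreads over about $\sqrt n$ values, and this dilutes the Bragg peaks of the individual square lattices.

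To prove Theorem~\ref{main}, it is enough to show that no nonzero $F\in L^2$ solves the Helmholtz equation $\Delta F+4\pi^2r^2F=0$ along the translation orbits. Let $F_n$ be the conditional expectation of such an $F$ given the supertile of level $n$ at the origin. Let $V_n$ consist of the functions which, on each such supertile, have the symmetries of the square lattice spanned by its legs. In Section~\ref{eigen} we propagate the martingale differences $F_{n+1}-F_n$ along straight lines and obtain
\begin{equation}\label{key}
\sum_n\operatorname{dist}(F_n,V_n)^2<\infty .
\end{equation}
In Section~\ref{fluct} we show that projecting successively onto the spaces $V_n$ runs a simple random walk on the orientations. Its fluctuations are incompatible with \eqref{key} unless $F=0$.

\section{Eigenfunctions on large supertiles}\label{eigen}

We begin with the hierarchical description of the invariant measure. From now on a \emph{tile of level} $m\in\Z$ is any triangle congruent to $5^{m/2}T$. Transporting Figure~\ref{fig} by a similarity divides it into five \emph{children}. Conversely, a tile has five \emph{parents}, one for each position $P_j$. Two children of the same tile are \emph{siblings}. Since descendants have shrinking diameters, every tile lies in the interior of one of its ancestors.

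Let $\Omega$ be the space of sequences $\om=(\om_n)_{n\ge0}$, where $\om_n$ is a tiling of the plane by tiles of level $n$ obtained by dissecting $\om_{n+1}$. Given a tile $t$ of level $n\ge0$, choose one of its parents uniformly at random, then a parent of that parent, and so on. Almost surely these ancestors exhaust the plane, and so they determine a point of $\Omega$. Its law $\nu_t$ satisfies
\begin{equation}\label{nu}
\nu_{gt}=g_*\nu_t\ \text{ for every isometry }g,\qquad
\nu_t=\frac15\sum_{t'\text{ parent of }t}\nu_{t'} .
\end{equation}
Let $\mu$ be the law of $g(\om-y)$, where $g\in O(2)$ and $y\in t$ are uniform, $\om$ has law $\nu_t$, and the three are independent. By \eqref{nu}, $\mu$ depends neither on $t$ nor on $n$. A fixed translation changes this law by $O(5^{-n/2})$ in total variation, so $\mu$ is invariant under all isometries. The map $\om\mapsto\om_0$ sends $\mu$ to the invariant measure on $X$. It therefore suffices to prove Theorem~\ref{main} on $L^2(\Omega,\mu)$.

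Let $t_n(\om)$ be the tile of $\om_n$ containing the origin, and let $\cF_n$ be the $\sigma$-algebra generated by $t_n$. These $\sigma$-algebras increase and generate, modulo $\mu$. The conditional law of $\om$ given $t_n=t$ is $\nu_t$.

Suppose that the spectral subspace $H_r$ of the circle $\{|\xi|=r\}$ is nonzero. It is invariant under $O(2)$, so it contains a nonzero vector on which rotations act by a character. The operators $\partial_1\pm i\partial_2$, formed from the generators of the translations, are bounded on $H_r$. Their product is $-4\pi^2r^2$, and they shift the index of the character by one in opposite directions. Hence $H_r$ contains a nonzero rotation invariant vector. Taking its even or odd part under a reflection, we obtain $F\in H_r$ with
\begin{equation}\label{equiv}
\|F\|=1,\qquad F(g\om)=\e(g)F(\om)\quad\text{for }g\in O(2),
\end{equation}
where either $\e=1$ or $\e=\det$. We extend $\e$ to all isometries through their linear parts, and we fix a Borel version of $F$ satisfying \eqref{equiv} everywhere.

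For $\mu$-almost every $\om$, the function $z\mapsto F(\om-z)$ is locally square integrable and solves $(\Delta+4\pi^2r^2)v=0$. The set of such $\om$ is invariant under isometries, so it has full measure for every $\nu_t$. Define
\[
U^t(z)=\int F(\om-z)\,d\nu_t(\om),\qquad z\in\R^2 .
\]
Let $B$ be a disc of radius $R$ centred in $t$, and let $B'$ be the disc of radius $R+\operatorname{diam}t$ centred at $0$. Integrating the $O(2)$-invariant function $\int_{B'}|F(\om-z)|^2dz$ against $\mu$ gives
\begin{equation}\label{bound}
\int_B|U^t|^2\le\int\!\!\int_B|F(\om-z)|^2\,dz\,d\nu_t(\om)\le|B'| .
\end{equation}
Thus $U^t$ is a well defined solution of the Helmholtz equation on the whole plane, and $U^{gt}\circ g=\e(g)U^t$ for every isometry $g$.

If $\Phi\in L^2(\cF_n)$ has the symmetry \eqref{equiv}, its \emph{profile} on a tile $t$ of level $n$ is the function $\Phi^t\in L^2(t)$ such that $\Phi(\om-z)=\Phi^t(z)$ when $z\in t\in\om_n$. We have $\Phi^{gt}\circ g=\e(g)\Phi^t$. The profile on one tile can be prescribed arbitrarily and determines $\Phi$, and $\langle\Phi,\Psi\rangle$ is the mean of $\Phi^t\overline{\Psi^t}$ over $t$. The profile of $F_n=\mathbb E(F\mid\cF_n)$ is $U^t|_t$. Therefore, for any tile $t'$ of level $n+1$,
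\begin{equation}\label{mart}
\delta_n^2:=\|F_{n+1}-F_n\|^2=\frac1{|t'|}\sum_{t\text{ child of }t'}\int_t|U^{t'}-U^t|^2,
\qquad\sum_n\delta_n^2\le1 .
\end{equation}

A \emph{grid} is a set $\La=u\Z[i]+b$, where $b$ belongs to the ring $\Z[i][1/5]$ and $u=i^a\la^j\bar\la^k$ is a unit of this ring. Let $\cT(\La)$ be the set of triangles with vertices in $\La$ whose legs have lengths $|u|$ and $2|u|$ and are parallel to $u$ or $iu$. The group $G(\La)$ of isometries preserving $\La$ acts transitively on $\cT(\La)$. We call a tile \emph{admissible} if it belongs to $\cT(\La)$ for some grid $\La$. Since $P\in\cT(\bar\la\Z[i])$ and $P_j\in\cT(\Z[i])$, the children and parents of an admissible tile are admissible. The grid of a parent is contained in the grid of its children.

Put $u_{2j}=5^j$, $u_{2j+1}=5^j\la$ and $\La_n=u_n\Z[i]$. Let $W_n$ be the space of locally square integrable functions $p$ on the plane with
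\[
p\circ g=\e(g)p\qquad\text{for all }g\in G(\La_n).
\]
For $p\in W_n$, let $\Phi_n[p]\in L^2(\cF_n)$ be the function whose profile is $p$ on one, and hence on every, tile of $\cT(\La_n)$. Set $V_n=\Phi_n[W_n]$. We can now state \eqref{key} precisely.

\begin{proposition}\label{periodic}
The distances $d_n=\operatorname{dist}(F_n,V_n)$ satisfy $\sum_nd_n^2<\infty$.
\end{proposition}

The proof needs two lemmas. The first says that a solution of the Helmholtz equation at high frequency is controlled along straight lines. For $a\in C_c^\infty(\R^2\times\R^2)$ and $h>0$ put
\[
\Op_h(a)v(z)=(2\pi h)^{-2}\iint e^{i(z-y)\cdot\xi/h}a(z,\xi)\chi(y)v(y)\,dy\,d\xi ,
\]
where $\chi\in C_c^\infty(\R^2)$ equals $1$ near the projection of $\supp a$ to the first factor. These operators are bounded on $L^2$ uniformly for $h<1$, and the choice of $\chi$ only matters up to $O(h^\infty)$. If $a\in C_c^\infty(\R^2)$ depends on $z$ alone, $\Op_h(a)$ is multiplication by $a$. The following statement combines the semiclassical elliptic and propagation estimates \cite[Theorems E.33 and E.47]{DZ} by a partition of unity.

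\begin{lemma}\label{rays}
Let $a$ be of either kind, and let $b_1,\dots,b_J\in C_c^\infty(\R^2\times\R^2)$. Assume that for each $(z,e)\in\supp a$ with $|e|=1$ there are $j$ and $\tau\in\R$ with $b_j(z+\tau e,e)\ne0$. Then there are a constant $C$ and a disc $B$ such that
\[
\|\Op_h(a)v\|_{L^2}\le C\sum_j\|\Op_h(b_j)v\|_{L^2}+Ch\|v\|_{L^2(B)}
\]
whenever $0<h<1$ and $(h^2\Delta+1)v=0$ on $\R^2$.
\end{lemma}

Put $h_n=(2\pi r5^{n/2})^{-1}$. We consider sequences $v=(v_n)$ of solutions of $(h_n^2\Delta+1)v_n=0$ that are bounded in $L^2(B)$ for every disc $B$. An oriented line $\ell$ with direction $e$ is \emph{negligible} for $v$ if $\sum_n\|\Op_{h_n}(b)v_n\|^2<\infty$ for some $b\in C_c^\infty(\R^2\times\R^2)$ which is nonzero at a point $(z,e)$ with $z\in\ell$. Since $\sum h_n^2<\infty$, Lemma~\ref{rays} gives the following facts.
\begin{enumerate}
\item[(N1)] If $\ell$ is negligible for $v$ and $v'$, it is negligible for $v\pm v'$.
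\item[(N2)] If $D$ is open and $\sum_n\|v_n\|^2_{L^2(D)}<\infty$, every oriented line meeting $D$ is negligible for $v$.
\item[(N3)] If $K$ is compact and every oriented line meeting $K$ is negligible for $v$, then $\sum_n\|v_n\|^2_{L^2(K)}<\infty$.
\end{enumerate}
For (N1), take $a$ supported close to one point $(z,e)$ over $\ell$. For (N2), take $b$ and its cutoff supported over $D$. For (N3), finitely many symbols $b_j$ suffice for a neighbourhood of $K\times S^1$, by compactness, and we take $a=a(z)$ equal to $1$ on $K$.

The second lemma is where the geometry of Figure~\ref{fig} enters. We say that a line \emph{cuts} a tile if it meets its interior.

\begin{lemma}\label{connect}
Let $\ell$ be any line. On the set of admissible tiles cut by $\ell$, consider the equivalence relation generated by declaring a tile equivalent to each of its parents. This relation has only one class.
\end{lemma}

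\begin{proof}
Siblings which are both cut by $\ell$ are equivalent. Call $\ell$ \emph{special} for a grid if it contains a point of the grid and is parallel to a side or a diagonal of its squares.

\smallskip
\emph{Step 1. If $\ell$ is not special for $\La$, all tiles of $\cT(\La)$ cut by $\ell$ are equivalent.}
After a similarity we may assume that $\La=\Z^2$ and that $\ell$ is the graph of an affine function $y(x)$ with slope in $[0,1]$.

A \emph{gate} is an open horizontal or vertical segment of length $2$ centred at a point of $\Z^2$. Each tile has a \emph{long gate}, the interior of its long leg. It also has a \emph{short gate}, which is centred at the right angle and contains the interior of the short leg. Applying $G(\Z^2)$ to Figure~\ref{fig}, we see that the following are pairs of siblings:
\begin{itemize}
\item a tile and its mirror image in its long leg, as $P_3$ and $P_4$;
\item the two halves of a $2\times1$ rectangle cut by a diagonal, as $P_2$ and $P_3$;
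\item two tiles on opposite sides of a gate which is short for one and long for the other, as $P_3$ or $P_4$ and $P_5$.
\end{itemize}

We say that $\ell$ \emph{crosses} a gate if it meets it transversally. Every tile cut by $\ell$ has a crossed gate, because the endpoints of the chord cannot both lie on the hypotenuse.

Fix a crossed gate. The four tiles having it as long gate are cut by $\ell$. So is at least one tile having it as short gate, since $\ell$ is not special. Any such tile is a sibling of the two long-gate tiles on the opposite side, and these are siblings of their mirror images. Hence all tiles which have this gate and are cut by $\ell$ are equivalent. Thus each crossed gate determines a class, and we must show that these classes coincide.

Let $[j,k]$ denote the vertical gate centred at $(j,k)$. It is crossed exactly when $|y(j)-k|<1$.

(a) If $[j,k]$ and $[j+1,k]$ are both crossed, they are equivalent. Indeed, they are the long gates of the two halves of a rectangle. For every $j$ there is such a $k$: as $\ell$ is not special, the interval $(y(j+1)-1,\,y(j)+1)$ contains an integer.

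(b) If $k<y(j)<k+1$, then $[j,k]$ and $[j,k+1]$ are equivalent. To see this, consider the rectangle $R$ with opposite corners $(j,k)$ and $(j+2,k+1)$. Let $t$ and $t'$ be its halves with right angles at these two corners. The tile $t$ is cut by $\ell$ and has the gate $[j,k]$.

If $y(j+2)\le k+1$, then $\ell$ cuts $t'$ and crosses its short gate $[j+2,k+1]$. This gate is equivalent to $[j,k+1]$ by two applications of (a). If $y(j+2)>k+1$, then $\ell$ crosses the top side of $R$. That side is the long gate of $t'$, and also of the half of $R$ with right angle at $(j,k+1)$, whose short gate is $[j,k+1]$. This proves (b).

By (a) and (b), all crossed vertical gates are equivalent. If a horizontal gate centred at $(j,k)$ is crossed, then $y(j-1)<k<y(j+1)$. As $\ell$ is not special, either $y(j+1)<k+1$ or $y(j-1)>k-1$. So one of $[j\pm1,k]$ is crossed, and it is the short gate of a tile whose long gate is the given horizontal one. This completes Step 1.

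\smallskip
\emph{Step 2. The same conclusion holds if $\ell$ is special for $\La$.}
Assume that $\La=\Z[i]$ and that $\ell$ is parallel to $v\in\{1,i,1+i,1-i\}$. The grid of a parent is a coset of $\la\Z[i]$ or of $\bar\la\Z[i]$. Since $\arg\la$ is not a multiple of $\pi/4$, the line is not special for these cosets. By Step 1, each coset determines a single class.

Take $t\in\cT(\La)$ cut by $\ell$. The half-turn $z\mapsto2+i-z$ exchanges $P_2$ and $P_3$, and $2+i\notin\bar\la\Z[i]$. Hence the parents in which $t$ occupies the positions $P_2$ and $P_3$ have as grids two distinct cosets $b+I$ and $b+d+I$ of the same ideal $I\in\{\la\Z[i],\bar\la\Z[i]\}$. The tiles $t+jv$, $j\in\Z$, are also cut by $\ell$, and they link $b+jv+I$ with $b+d+jv+I$. Both $v$ and $d$ generate $\Z[i]/I\cong\Z/5\Z$, so all five cosets of $I$ determine the same class. Finally, $P_1$ and $P_2$ are mirror images, so every tile of $\cT(\La)$ has a parent whose grid is a coset of $I$.

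\smallskip
\emph{Step 3. All grids determine the same class.}
Any two grids are contained in $5^{-k}\Z[i]$ for large $k$, through chains of inclusions of index $5$. Up to similarity, it is therefore enough to compare $\La=\Z[i]$ with $\La'=\bar\la\Z[i]$. Let $G'$ be the group generated by the translations in $\La'$ and the multiplication by $i$. The images of $P$ under $G'$ lie in $\cT(\La')$, and their children lie in $\cT(\La)$. It suffices to find one of these children that is cut by $\ell$.

The images of the hypotenuse of $P_1$ under $G'$ are all the sides of the squares of $\La'$. If $\ell$ misses $\La'$, it meets one of these sides transversally at an interior point, and so it cuts an image of $P_1$. Otherwise we may assume that $0\in\ell$. The only lines through $0$ that cut none of $P_1,\dots,P_5$ are $\R\bar\la$, $\R i$ and $\R\la$. No two of them are perpendicular, so $\ell$ or $i\ell$ cuts some $P_j$.
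\end{proof}

\begin{proof}[Proof of Proposition~\ref{periodic}]
For an admissible tile $t$ of level $m$ put
\[
v^t_n(z)=U^{5^{n/2}t}(5^{n/2}z)\quad\text{if }n\ge\max(0,-m),
\]
and $v_n^t=0$ otherwise. By \eqref{bound}, $v^t$ is a sequence of the kind considered above. If $t'$ is a parent of $t$, then \eqref{mart} gives
\begin{equation}\label{child}
\sum_n\|v_n^{t'}-v_n^t\|^2_{L^2(t)}<\infty .
\end{equation}
By (N2), every oriented line cutting $t$ is then negligible for $v^{t'}-v^t$. By (N1) and Lemma~\ref{connect}, an oriented line that cuts any two admissible tiles $t$ and $t'$ is negligible for $v^t-v^{t'}$.

Now let $t\in\cT(\Z[i])$. Choose ancestors $\hat t$ of $t$ and $\hat T$ of $T$ containing these tiles in their interiors. Every line meeting the compact set $t\cap T$ cuts both $\hat t$ and $\hat T$. Applying (N3) to $v^{\hat t}-v^{\hat T}$, and \eqref{child} along the two chains of ancestors, we get
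\begin{equation}\label{overlap}
\sum_n\|v_n^t-v_n^T\|^2_{L^2(t\cap T)}<\infty .
\end{equation}

Each unit square lies in four lattice rectangles of size $2\times1$ or $1\times2$, and each rectangle has two diagonals. So almost every point lies in exactly eight tiles of $\cT(\Z[i])$. Define
\[
p_n=\frac18\sum_{t\in\cT(\Z[i])}\mathbf 1_t\,v_n^t .
\]
Then $p_n\circ g=\e(g)p_n$ for all $g\in G(\Z[i])$. After the similarity $z\mapsto u_nz$, the function $p_n$ becomes an element of $W_n$, and $v_n^T|_T$ becomes the profile of $F_n$. Hence $d_n\le\|v_n^T-p_n\|_{L^2(T)}$. Only finitely many $t$ meet $T$, so these norms are square summable by \eqref{overlap}.
\end{proof}

\section{Fluctuations of orientations}\label{fluct}

In this section we derive a contradiction from Proposition~\ref{periodic}, and then we prove Theorem~\ref{almost}. Let $\mathcal B$ be the Hilbert space with orthonormal basis $\{e_\xi\}_{\xi\in\C}$. Through Fourier series it contains every $W_n$, and for functions with a common lattice of periods its inner product is the mean of $p\bar q$ over the plane. The reflection
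\[
s_n(z)=(u_n/\bar u_n)\,\bar z
\]
belongs to $G(\La_n)$. It equals $s(z)=\bar z$ for even $n$ and $s'(z)=(\la/\bar\la)\bar z$ for odd $n$. Define orthogonal projections on $\mathcal B$ by
\[
Q_np=\tfrac12\bigl(p+\e(s_n)\,p\circ s_n\bigr),
\]
and let $\Pi_n$ be the orthogonal projection of $L^2(\Omega)$ onto $V_n$.

\begin{lemma}\label{project}
The map $\Phi_n:W_n\to V_n$ is an isometry. If $p\in W_{n-1}$, then $Q_np\in W_n$ and $\Pi_n\Phi_{n-1}[p]=\Phi_n[Q_np]$.
\end{lemma}

\begin{proof}
Suppose a function is $\La_n$-periodic and invariant under $z\mapsto-z$. Its mean over a tile $t\in\cT(\La_n)$ then equals its mean over the plane. Indeed, the function is invariant under the half-turn about the midpoint of the hypotenuse, and $t$ together with its image under this half-turn forms two squares of the grid. Applying this to $|p|^2$ proves the first assertion.

Let $p\in W_{n-1}$. Since $\La_n\subset\La_{n-1}$, the function $p$ is invariant under the translations in $\La_n$ and under multiplication by $i$. These generate a subgroup of index two in $G(\La_n)$ that does not contain $s_n$. Hence $Q_np\in W_n$.

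By Figure~\ref{fig} or its mirror image, some $t\in\cT(\La_n)$ has all its children in $\cT(\La_{n-1})$. The profile of $\Phi_{n-1}[p]$ on this tile is $p$. So for $q\in W_n$, the first paragraph applied to $p\bar q$ gives
\[
\langle\Phi_{n-1}[p],\Phi_n[q]\rangle=\langle p,q\rangle_{\mathcal B}=\langle Q_np,q\rangle_{\mathcal B}
=\langle\Phi_n[Q_np],\Phi_n[q]\rangle .\qedhere
\]
\end{proof}

\begin{lemma}\label{walk}
There is a constant $C$ such that, for $\xi\ne0$ and $N>m$,
\[
\|Q_N\cdots Q_{m+1}e_\xi\|^2_{\mathcal B}\le C(N-m)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The rotation $s's$ is multiplication by $(3+4i)/5$. This number is not an algebraic integer, so it is not a root of unity. Hence $s$ and $s'$ generate an infinite dihedral group. Its Cayley graph is a line whose edges are labelled alternately by $s$ and $s'$.

Let $g_m=1$, and let $g_n$ be $g_{n-1}$ or $g_{n-1}s_n$ according to independent fair coin tosses. Then
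\[
Q_N\cdots Q_{m+1}e_\xi=\mathbb E\bigl[\e(g_N)\,e_{g_N^{-1}\xi}\bigr].
\]
The vertex $g_n$ is a uniformly chosen endpoint of the edge $E_n=\{g_{n-1},g_{n-1}s_n\}$, and $E_{n+1}$ is the other edge at $g_n$. Thus the edges $E_n$ perform a simple random walk on the line. Consequently $g_N$ takes any given value with probability $O((N-m)^{-1/2})$.

The stabilizer of $\xi$ has at most two elements. So each coefficient of $Q_N\cdots Q_{m+1}e_\xi$ is $O((N-m)^{-1/2})$. The absolute values of the coefficients sum to at most $1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $H_r\neq\{0\}$, and let $F$ be as in \eqref{equiv}. Fix $m$, and put $\Psi_m=\Pi_mF$ and $\Psi_n=\Pi_n\Psi_{n-1}$ for $n>m$. Write $\Psi_m=\Phi_m[p]$. By Lemma~\ref{project}, $\Psi_N=\Phi_N[Q_N\cdots Q_{m+1}p]$. By Lemma~\ref{walk}, $Q_N\cdots Q_{m+1}p$ converges in $\mathcal B$ to the constant term of $p$, which is zero if $\e=\det$. So $\Psi_N$ converges to a constant in $L^2(\Omega)$. Since $r>0$, the function $F$ is orthogonal to the constants, and therefore $\langle F,\Psi_N\rangle\to0$.

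The difference $\Psi_{n-1}-\Psi_n$ is $\cF_n$-measurable and orthogonal to $V_n$. Hence
\[
|\langle F,\Psi_{n-1}-\Psi_n\rangle|=|\langle F_n-\Pi_nF_n,\Psi_{n-1}-\Psi_n\rangle|
\le d_n\|\Psi_{n-1}-\Psi_n\| .
\]
Moreover $\|\Psi_{n-1}-\Psi_n\|^2=\|\Psi_{n-1}\|^2-\|\Psi_n\|^2$. Summing over $n>m$ and using the Cauchy--Schwarz inequality, we find
\[
\|\Pi_mF\|^2=\langle F,\Psi_m\rangle\le\|\Pi_mF\|\Bigl(\sum_{n>m}d_n^2\Bigr)^{1/2}.
\]
By Proposition~\ref{periodic}, $\Pi_mF\to0$ as $m\to\infty$. On the other hand, $\|F_m-\Pi_mF\|=d_m\to0$ and $F_m\to F$. Thus $F=0$, contrary to \eqref{equiv}.
\end{proof}

It remains to show that the $\sqrt n$ spreading is all that separates the spectrum from having rings.

\begin{proof}[Proof of Theorem~\ref{almost}]
Choose a nonnegative radial $\phi\in C_c^\infty(\R^2)$, supported in the disc of radius $1/5$ about $0$, with $\widehat\phi(\xi)>0$. Then $\phi(\cdot-c(t))$ is supported inside $t$. Let $f_m$ be the function \eqref{dworkin} with $w(o)=o^m$.

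Let $S$ be a tile of level $n$, and let $\rho_o$ be the proportion of its $5^n$ descendants of level $0$ which have orientation $o$. Choose one of these descendants uniformly at random. Let $\chi_j=\pm1$ be the handedness of its ancestor of level $j$. With a suitable sign convention, its orientation is that of $S$ multiplied by $\exp(4i(\chi_1+\dots+\chi_n)\arg\la)$. Three of the five children of a tile have the opposite handedness to it, so $\mathbb E\chi_j\chi_k=(-1/5)^{|j-k|}$ and $\mathbb E(\chi_1+\dots+\chi_n)^2=O(n)$. By Chebyshev's inequality, at least half of the descendants share $O(\sqrt n)$ orientations. Hence
\begin{equation}\label{an}
a_n:=\sum_o\rho_o^2\ge c\,n^{-1/2}.
\end{equation}

The square lattice of each descendant contains the vertices of $S$. So the descendants with orientation $o=u^4$ have the same lattice, and their control points differ by elements of $u\Z[i]$. Let $c_o$ be one of these control points and put $\xi_o=u\xi$. Then $e_{\xi_o}(c(t)-c_o)=1$ whenever $o(t)=o$. Make these choices for one tile $S$ and transport them to all tiles of level $n$ by isometries. Define $\Theta_m\in L^2(\Omega)$ by
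\[
\Theta_m(\om-z)=\sum_o\rho_o\,o^m\,e_{\xi_o}(z-c_o)\qquad\text{for }z\in S\in\om_n .
\]
Averaging over $m=1,\dots,M$ and letting $M\to\infty$ removes all terms involving two different orientations. By bounded convergence,
\begin{equation}\label{cesaro}
\frac1M\sum_{m=1}^M\langle f_m,\Theta_m\rangle\to\widehat\phi(\xi)\,a_n,\qquad
\frac1M\sum_{m=1}^M\|\Theta_m\|^2\to a_n .
\end{equation}

Let $\widehat\kappa:\R^2\to[0,1]$ be a smooth radial function which is supported in $A(r,\eta)$, equals $1$ on the circle of radius $r$, and has derivatives of order $k$ bounded by $C_k\eta^{-k}$. Then $|\kappa(z)|\le C_k(1+\eta|z|)^{-k}$ for every $k$. Let $K$ be convolution by $\kappa$ along the orbits.

On each tile of level $n$, the function $\Theta_m$ agrees with a combination of plane waves of frequency $r$ which is bounded by $1$. Convolution by $\kappa$ reproduces such a combination. So $|K\Theta_m-\Theta_m|\le C\eta$ if $t_n(\om)$ contains the disc of radius $\eta^{-2}$ about $0$. The complementary event has probability $O(\eta^{-2}5^{-n/2})$, and on it the difference is $O(\eta^{-2})$.

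Take the least $n$ with $5^{n/2}\ge\eta^{-8}$. Then $\|K\Theta_m-\Theta_m\|\le C\eta$ uniformly in $m$, and hence
\[
|\langle f_m,\Theta_m\rangle|\le\sigma_{f_m}(A(r,\eta))^{1/2}\|\Theta_m\|+C\eta .
\]
Combining this with \eqref{cesaro} and \eqref{an}, we get, for small $\eta$,
\[
\sup_{m\ge1}\sigma_{f_m}(A(r,\eta))\ge c\,|\log\eta|^{-1/2}.
\]

Put $\eta_j=\exp(-2^j)$. For all large $j$ choose $m_j$ with $\sigma_{f_{m_j}}(A(r,\eta_j))\ge c\,2^{-j/2}$, and let $w(o)=\sum_jj^{-2}o^{m_j}$. Rotations act on the functions $f_m$ by distinct characters, and they commute with the spectral projection onto an annulus. The projections of the $f_m$ are therefore orthogonal, and
\[
\sigma_{f_w}(A(r,\eta_j))\ge c\,j^{-4}2^{-j/2}.
\]
The theorem follows from \eqref{dworkin} and from monotonicity in $\eta$.
\end{proof}

\medskip

\textbf{Acknowledgement} The use of Gaussian fluctuations to decide a case that exponents leave open is in the spirit of \cite{HJJL}. Square summable martingale differences along a sequence of towers appear in the eigenvalue criterion of Bressaud, Durand and Maass \cite{BDM}. Lemma~\ref{rays} is used here as in geometric control theory \cite{BLR}. The square lattices hidden in the pinwheel tiling were pointed out in \cite{BFG1}.

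\begin{thebibliography}{HJJL}

\bibitem[A]{A} F. Adiceam (ed.), \emph{Open problems and conjectures related to the theory of mathematical quasicrystals}, Arnold Math. J. \textbf{2} (2016), 579--592.

\bibitem[BFG1]{BFG1} M. Baake, D. Frettl\"oh and U. Grimm, \emph{A radial analogue of Poisson's summation formula with applications to powder diffraction and pinwheel patterns}, J. Geom. Phys. \textbf{57} (2007), 1331--1343.

\bibitem[BFG2]{BFG2} M. Baake, D. Frettl\"oh and U. Grimm, \emph{Pinwheel patterns and powder diffraction}, Philos. Mag. \textbf{87} (2007), 2831--2838.

\bibitem[BGM]{BGM} M. Baake, F. G\"ahler and N. Ma\~nibo, \emph{Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction}, Comm. Math. Phys. \textbf{370} (2019), 591--635.

\bibitem[BL]{BL} M. Baake and D. Lenz, \emph{Dynamical systems on translation bounded measures: pure point dynamical and diffraction spectra}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1867--1893.

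\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem[BDM]{BDM} X. Bressaud, F. Durand and A. Maass, \emph{Necessary and sufficient conditions to be an eigenvalue for linearly recurrent dynamical Cantor systems}, J. London Math. Soc. (2) \textbf{72} (2005), 799--816.

\bibitem[BS]{BS} A. I. Bufetov and B. Solomyak, \emph{On substitution automorphisms with pure singular spectrum}, arXiv:2003.11287.

\bibitem[D]{D} S. Dworkin, \emph{Spectral theory and X-ray diffraction}, J. Math. Phys. \textbf{34} (1993), 2965--2967.

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Grad. Stud. Math. 200, Amer. Math. Soc., 2019.

\bibitem[GD]{GD} U. Grimm and X. Deng, \emph{Some comments on pinwheel tilings and their diffraction}, J. Phys.: Conf. Ser. \textbf{284} (2011), 012032.

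\bibitem[HJJL]{HJJL} R. Hovila, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and F. Ledrappier, \emph{Singularity of projections of 2-dimensional measures invariant under the geodesic flow}, Comm. Math. Phys. \textbf{312} (2012), 127--136.

\bibitem[MPS]{MPS} R. V. Moody, D. Postnikoff and N. Strungaru, \emph{Circular symmetry of pinwheel diffraction}, Ann. Henri Poincar\'e \textbf{7} (2006), 711--730.

\bibitem[R1]{R1} C. Radin, \emph{The pinwheel tilings of the plane}, Ann. of Math. (2) \textbf{139} (1994), 661--702.

\bibitem[R2]{R2} C. Radin, \emph{Space tilings and substitutions}, Geom. Dedicata \textbf{55} (1995), 257--264.

\bibitem[ST]{ST} B. Solomyak and R. Trevi\~no, \emph{Spectral cocycle for substitution tilings}, arXiv:2201.00749.

\end{thebibliography}

\end{document}
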